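\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calY}{{\mathcal Y}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
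\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\WC}{WC}

\title{Periods of torsors and essential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the essential $p$-dimension of the torsors of period dividing $n$ under an arbitrary abelian variety in characteristic $0$. When the abelian variety is principally polarized of dimension $g$ and is allowed to vary, the answer is $g(g+1)/2+q^{2g}/p$, provided the $p$-part $q$ of $n$ exceeds $2$. In particular, genus $1$ curves of period dividing $n$ have essential $p$-dimension $q^2/p+1$. The proof extends the incompressibility theorem of Karpenko and Merkurjev from splitting fields to torsors under abelian varieties. We also show that genus $1$ curves of period dividing $P$ and index dividing $I$ have essential dimension $I+1$ whenever $P<I<P^2$ are powers of one prime.
\end{abstract}

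\maketitle

\section{Introduction}

Suppose $C$ is a smooth projective curve of genus $g$ over an extension of a field $k$ of characteristic $0$. Brosnan, Reichstein and Vistoli \cite{BRV} asked how many independent parameters are needed to define $C$. They found that the answer is $2$ for $g=0$, $5$ for $g=2$ and $3g-3$ for $g\ge3$, but that in genus $1$ there is no bound. The reason is that a genus $1$ curve is a torsor under its Jacobian, and its period can be arbitrarily large. The same happens in higher dimension. Principally polarized abelian varieties have finite essential dimension, computed by Fakhruddin in the appendix to \cite{BRV}, and the torsors under a complex abelian variety $A$ need $2\dim A$ parameters \cite{Brosnan}. Yet there is no bound for the torsors under a nonzero abelian variety over a number field \cite{BS}.

This leaves the problem of finding the number of parameters once the period is bounded. The method of \cite{BRV,BS} is to compare torsors under $A$ with torsors under $A[n]$. For genus $1$ curves it is applied in \cite{BRV} to a Tate curve, and gives a lower bound that is linear in the prime power $n$. The essential $p$-dimension of $A[n]$ is given by a formula of L\"otscher, MacDonald, Meyer and Reichstein \cite[Theorem 1.3]{LMMR}, which builds on \cite{KM} and has been extended to finite gerbes in \cite{Yang}. However, an $A[n]$-torsor amounts to an $A$-torsor together with a rational point on its $n$-th multiple. Forgetting the point could save as many as $\dim A$ parameters (cf. \cite[Theorem 3.2]{BRV}), so these results determine the answer only up to an error of that size.

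In this paper we prove that no parameters are saved, and so obtain exact values. For essential dimension itself this is elementary (Proposition~\ref{prop:absolute}). For essential $p$-dimension, where a formula is available, the difficulty is that $A$ acquires many new points over extensions of degree prime to $p$. We deal with this in Theorem~\ref{thm:incompressible}, which says that a product of Severi--Brauer varieties cannot be compressed even with the help of a torsor under an abelian variety. The idea is to follow a Brauer class in cohomology with coefficients in $\mu_N$. This produces line bundles that are trivial along the torsor but have a nonzero intersection number. The applications are as follows.

\subsubsection{Application to a fixed abelian variety}
Let $q$ be the largest power of $p$ dividing $n$. Theorem~\ref{thm:fixedA} shows that the essential $p$-dimension of the $A$-torsors of period dividing $n$ is the least size of a generating set of $A^\vee[q]$ that is stable under a Sylow $p$-subgroup of the image of Galois. No hypothesis on $A$ is needed.

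\subsubsection{Application to varying abelian varieties}
Theorem~\ref{thm:moduli} shows that, for $q>2$, the torsors of period dividing $n$ under principally polarized abelian varieties of dimension $g$ have essential $p$-dimension
\[
	\frac{g(g+1)}{2}+\frac{q^{2g}}{p}\,.
\]
Taking $g=1$, the number of parameters needed for genus $1$ curves of period $p^a$ grows like the square of the period as $a\to\infty$ (Corollary~\ref{cor:genus1}). We do not determine the absolute essential dimension of these two classes of objects exactly.

\subsubsection{Application to period and index}
The period $P$ and the index $I$ of a genus $1$ curve satisfy $P\mid I\mid P^2$. For prime powers strictly between the two extremes we do determine the absolute essential dimension. It is $I+1$, by Theorem~\ref{thm:PI}. The closest earlier computation is that of Berhuy and Favi for plane cubics \cite{BFcubics}. A different link between essential dimension and the period-index problem, through the Picard stack of a fixed curve, is studied in \cite{Gao}.

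\subsection{Notation}
All fields contain a fixed field $k$ of characteristic $0$. We fix a prime $p$ and a positive integer $n$, and write $q$ for the largest power of $p$ dividing $n$. Cohomology is \'etale or Galois cohomology, and $\Gal_K$ is the absolute Galois group of $K$. For a scheme $W$, the connecting map of the Kummer sequence is denoted $c_N:\Pic(W)\to\HH^2(W,\mu_N)$. Its kernel is $N\Pic(W)$, and its image consists of the classes that vanish in $\Br(W)$.

Let $x$ be an element over $K$ of a functor from extensions of $k$ to sets. Its \defi{essential dimension} $\ed(x)$ is the least transcendence degree over $k$ of a subfield to which $x$ descends. Its \defi{essential $p$-dimension} $\ed_p(x)$ is the minimum of $\ed(x_{K'})$ over finite extensions $K'/K$ of degree prime to $p$. The corresponding invariants of the functor are the suprema over all $K$ and $x$, and those of a group scheme $G$ are those of $\HH^1(-,G)$. A finite group scheme with a faithful representation of dimension $e$ has essential dimension at most $e$ \cite[Proposition 4.11]{BF}.

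A field is \defi{$p$-closed} if its absolute Galois group is a pro-$p$ group. The fixed field of a Sylow $p$-subgroup of $\Gal_K$ is a \defi{$p$-closure} of $K$. For the functors considered here, $\ed_p(x)$ is the essential dimension of $x$ over a $p$-closure of $K$ \cite[Lemma 3.3]{LMMR}.

\section{Severi--Brauer varieties and torsors}\label{sec:SB}

\begin{Definition}
Let $F$ be a field. A sequence $\beta_1,\dots,\beta_r$ in $\HH^2(F,\mu_p)=\Br(F)[p]$ is \defi{minimal} if its nonzero terms are linearly independent, and each nonzero $\beta_i$ has the least index among the elements of $\langle\beta_1,\dots,\beta_r\rangle$ that are not in $\langle\beta_1,\dots,\beta_{i-1}\rangle$.
\end{Definition}

Fix a minimal sequence. Let $X_i$ be the Severi--Brauer variety of the division algebra with class $\beta_i$, so $d_i:=\dim X_i=\ind(\beta_i)-1$. Put $X=X_1\times\dots\times X_r$ and $d=\sum d_i$. We will use the following result of Karpenko and Merkurjev.

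\begin{Proposition}[{\cite[Proposition 2.2]{KM}}]\label{prop:KM}
For every $j>0$, the image of $\CH^j(X)\to\CH^j(X_{\overline F})$ is contained in $p\CH^j(X_{\overline F})$.
\end{Proposition}

\begin{Theorem}\label{thm:incompressible}
Let $L'/F(X)$ be a finite extension of degree prime to $p$, and let $F\subset\kappa\subset L'$ be an intermediate field. Suppose there are an abelian variety $B$ over $F$, a $B$-torsor $T$ over $\kappa$ and a positive multiple $N$ of $p$ such that
\begin{enumerate}
	\item $T(L')\ne\emptyset$, and
	\item every $\beta_i$ has trivial image in $\HH^2(T,\mu_N)$.
\end{enumerate}
Then $\trdeg_F\kappa=d$.
\end{Theorem}

\begin{Remark}
The case $B=0$ is the incompressibility theorem \cite[Theorem 2.1]{KM}. Applying that theorem to the residue field of a point of $T$ gives only $\trdeg_F\kappa\ge d-\dim B$.
\end{Remark}

The proof compares two computations of one intersection number, carried out in the next two lemmas.

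\begin{Lemma}\label{lem:nonzero}
Let $X'$ be a smooth projective integral $F$-scheme, and let $\pi:X'\to X$ be a generically finite morphism of degree prime to $p$. Suppose $M_1,\dots,M_r\in\Pic(X')$ are such that $c_N(M_i)$ is the image of $\beta_i$. Then $\deg(M_1^{d_1}\cdots M_r^{d_r})\ne0$.
\end{Lemma}

\begin{proof}
We may discard the indices with $\beta_i=0$, as they have $d_i=0$. Let $h_i$ be the hyperplane class on $(X_i)_{\overline F}$. Since $\beta_i$ has order $p$, the group $\Pic(X_i)$ is generated by $ph_i$. Since $\beta_i$ vanishes in $\Br(X_i)$, its image in $\HH^2(X_i,\mu_p)$ is $c_p(a_i\cdot ph_i)$ for some $a_i\in\Z$. This image is nonzero by the Hochschild--Serre spectral sequence, because $\HH^1((X_i)_{\overline F},\mu_p)=0$. Hence $p\nmid a_i$.

The image of $\beta_i$ in $\HH^2(X_i,\mu_N)$ is therefore $c_N(a_iNh_i)$. It follows that $M_i=\pi^*(a_iNh_i)+ND_i$ for some $D_i\in\Pic(X')$. Computing over $\overline F$, we find
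\[
	\deg\prod_iM_i^{d_i}=N^d\deg\prod_i(a_i\pi^*h_i+D_i)^{d_i}\,.
\]
Expand the product on the right. A monomial of degree $j>0$ in the $D_i$ is defined over $F$, so its pushforward under $\pi$ lies in $\CH^j(X)$. By the projection formula and Proposition~\ref{prop:KM}, every term involving some $D_i$ has degree divisible by $p$. The remaining term has degree $\deg(\pi)\prod a_i^{d_i}$, which is prime to $p$.
\end{proof}

\begin{Lemma}\label{lem:zero}
Let $\kappa/F$ be finitely generated of transcendence degree $e$, and let $T$ be a $B$-torsor over $\kappa$ satisfying condition (2) of Theorem~\ref{thm:incompressible}. Then there are a smooth projective $F$-scheme $W$, an $F$-morphism $T\to W$ and classes $M_1,\dots,M_r\in\Pic(W)$ such that $c_N(M_i)$ is the image of $\beta_i$, and every monomial of degree greater than $e$ in the $M_i$ vanishes in $\CH(W)\otimes\Q$.
\end{Lemma}

\begin{proof}
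The class of $T$ has finite order, so $T$ is induced from a torsor $\Spec R\to\Spec\kappa$ under a finite $F$-subgroup $H\subset B$. Normalize a projective model of $\kappa$ in $R$ and apply functorial resolution of singularities. This gives a smooth projective $F$-scheme $Y$ of pure dimension $e$ with an action of $H$, whose scheme of generic points is $\Spec R$.

Let $H$ act on $B\times Y$ by $h\cdot(b,y)=(b-h,hy)$. The action is free, so $W=(B\times Y)/H$ is smooth and projective and $\rho:B\times Y\to W$ is finite \'etale. The generic fiber of $W\to Y/H$ is $T$, and it is dense in $W$. In particular $W$ is integral and $\Br(W)\to\Br(T)$ is injective. So $\beta_i$ vanishes in $\Br(W)$, and its image in $\HH^2(W,\mu_N)$ is $c_N(M_i)$ for some $M_i\in\Pic(W)$.

By (2), the restriction of $M_i$ to $T$ lies in $N\Pic(T)$. The map $\Pic(W)\to\Pic(T)$ is surjective, with kernel generated by the prime divisors disjoint from $T$. After changing $M_i$ by an element of $N\Pic(W)$, we may thus represent it by a divisor disjoint from $T$. No component of the pullback of this divisor to $B\times Y$ dominates a component of $Y$. Since $B$ is geometrically integral, $\rho^*M_i$ is the pullback of a divisor class on $Y$. Monomials of degree greater than $\dim Y=e$ in such classes vanish, and $\rho^*$ is injective on $\CH(W)\otimes\Q$.
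\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:incompressible}]
As a subfield of $L'$, the field $\kappa$ is finitely generated over $F$ of transcendence degree $e\le d$. Take $W$ and $M_i$ as in Lemma~\ref{lem:zero}. A point of $T(L')$ gives an $F$-morphism $\Spec L'\to W$. Choose a smooth projective model $X'$ of $L'$ on which this map and the map to $X$ are both morphisms. By Lemma~\ref{lem:nonzero}, the pullback of $M_1^{d_1}\cdots M_r^{d_r}$ to $X'$ has nonzero degree. Lemma~\ref{lem:zero} then gives $d\le e$.
\end{proof}

\section{Generic coverings of a torsor}\label{sec:coverings}

Let $A$ be an abelian variety over a $p$-closed field $F$, and let $Z\subset A$ be a subgroup with a given isomorphism $Z\simeq\mu_p^r$. Fix $\xi'\in\HH^1(F,A/Z)$. The obstruction to lifting $\xi'$ to an $A$-torsor is its coboundary
\[
	\beta=(\beta_1,\dots,\beta_r)\in\HH^2(F,Z)=\HH^2(F,\mu_p)^r\,.
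\]
Assume that this sequence is minimal. Let $X$ be as in Section~\ref{sec:SB} and put $L=F(X)$. Then $\beta_L=0$, so $\xi'_L$ lifts to a class $\xi_L\in\HH^1(L,A)$.

\begin{Definition}
Let $K=L(u_1,\dots,u_r)$ be a rational function field, and let $(u)\in\HH^1(K,Z)=(K^\times/K^{\times p})^r$ be the class of $(u_1,\dots,u_r)$. The \defi{generic covering} attached to $\xi_L$ is $\xi=\xi_L+(u)\in\HH^1(K,A)$.
\end{Definition}

This construction, and the use of a valuation to account for the $u_i$, are adapted from the treatment of gerbes in \cite[Section 4]{BRV} and \cite[Section 3]{KM}.

\begin{Theorem}\label{thm:lower}
Let $K'/K$ be a finite extension of degree prime to $p$. If $\xi_{K'}$ descends to an $A$-torsor over an intermediate field $F\subset K_1\subset K'$, then $\trdeg_FK_1\ge\sum_i\ind(\beta_i)$.
\end{Theorem}

\begin{proof}
Let $\xi_1\in\HH^1(K_1,A)$ restrict to $\xi_{K'}$. Choose a positive multiple $N$ of $p$ that kills $\xi_1$ and $\xi_L$, and lift these classes to $\eta_1\in\HH^1(K_1,A[N])$ and $\eta_L\in\HH^1(L,A[N])$. There is a point $a\in A(K')$ such that
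\begin{equation}\label{eq:eta}
	\eta_1=\eta_L+(u)+\delta(a)\quad\text{in }\HH^1(K',A[N])\,,
\end{equation}
where $\delta$ is the Kummer map.

Give $K$ the lexicographic monomial valuation in the $u_i$. It is trivial on $L$, with value group $\Z^r$ and residue field $L$. There is no defect in residue characteristic $0$, so it has an extension $v'$ to $K'$ whose ramification index and residue degree are prime to $p$. Let $L'$ be the residue field of $v'$. Let $\Lambda$ and $\kappa\subset L'$ be the value group and the residue field of $v'|_{K_1}$. Then $\Lambda$ is free abelian of rank at most $r$. Since $X$ is geometrically integral, the algebraic closure of $F$ in $L'$ has degree dividing $[L':L]$ over $F$. As $F$ is $p$-closed, it is algebraically closed in $L'$. Hence $\Gal_\kappa\to\Gal_F$ is surjective.

Extend $v'$ to an algebraic closure. Let $I'\subset\Gamma'$ and $I_1\subset\Gamma_1$ be the inertia and decomposition groups of $K'$ and $K_1$. There is an equivariant isomorphism $I_1\simeq\Hom(\Lambda,\widehat\Z(1))$. The map $\Gamma_1\to\Gal_\kappa$ has a section, obtained by adjoining compatible roots of elements whose values form a basis of $\Lambda$. Both inertia groups act trivially on $A[N]$. So $\eta_1$ restricts to an equivariant homomorphism $I_1\to A[N]$, whose image we call $D$. The group $\Gal_\kappa$ acts on $D$ through the cyclotomic character. Therefore $D$ is an $F$-subgroup of $A[N]$, all of whose characters are defined over $F$.

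Since $A$ is proper, $a$ extends over the valuation ring of $v'$ and has a reduction $\bar a\in A(L')$. Since multiplication by $N$ is \'etale, $\delta(a)$ is unramified at $v'$, with specialization $\delta(\bar a)$. The class $\eta_L$ is also unramified. On the other hand $(u)$ maps $I'$ onto $Z$, because the ramification index of $v'$ is prime to $p$. Thus \eqref{eq:eta} gives $Z\subset D$. Hence $D$ cannot be generated by fewer than $r$ elements, and $\Lambda$ has rank $r$. Abhyankar's inequality now yields
\begin{equation}\label{eq:abhyankar}
	\trdeg_FK_1\ge r+\trdeg_F\kappa\,.
\end{equation}

Put $B=A/D$. Let $\theta\in\HH^1(\kappa,A[N])$ be the pullback of $\eta_1$ along the section $\Gal_\kappa\to\Gamma_1$, and let $\zeta$ be its image in $\HH^1(\kappa,A)$. Modulo $D$, the restriction of $\eta_1$ to $\Gamma_1$ is the inflation of $\theta$. Reduce \eqref{eq:eta} modulo $D$ and restrict it to $\Gamma'$. As inflation is injective, we obtain
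\[
	\theta=\eta_L+\delta(\bar a)\quad\text{in }\HH^1(L',A[N]/D)\,.
\]
The class $\delta(\bar a)$ dies in $\HH^1(L',A)$, so $\zeta$ and $\xi'$ have the same image in $\HH^1(L',B)$. Let $T$ be the $B$-torsor over $\kappa$ whose class is the image of $\xi'$ minus the image of $\zeta$. We have shown that $T(L')\ne\emptyset$.

Finally, consider the coboundary map for $0\to D\to A\to B\to0$. It kills the image of $\zeta$, so it sends the class of $T$ to the image of $\beta$ in $\HH^2(\kappa,D)$. A torsor becomes trivial when pulled back to itself, so $\beta$ has trivial image in $\HH^2(T,D)$. The $i$-th coordinate $Z\to\mu_p$ extends to a character $D\to\mu_N$, which is defined over $F$. Hence $\beta_i$ has trivial image in $\HH^2(T,\mu_N)$. Theorem~\ref{thm:incompressible} gives $\trdeg_F\kappa=\sum_i(\ind(\beta_i)-1)$, and \eqref{eq:abhyankar} completes the proof.
\end{proof}

\section{Torsors under a fixed abelian variety}

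Let $A$ be an abelian variety over $k$, and let $\WC_n(A)$ be the functor $K\mapsto\HH^1(K,A)[n]$. The Weil pairing identifies the character group of $A[q]$ with $A^\vee[q](\overline k)$.

\begin{Definition}
Let $S$ be a Sylow $p$-subgroup of the image of $\Gal_k$ acting on $A^\vee[q](\overline k)$. We write $\omega(A,q)$ for the least cardinality of an $S$-stable subset that generates $A^\vee[q](\overline k)$.
\end{Definition}

Since Sylow subgroups are conjugate, this does not depend on $S$.

\begin{Theorem}\label{thm:fixedA}
We have $\ed_p(\WC_n(A))=\omega(A,q)$. Moreover, some $A$-torsor of period dividing $q$ has essential $p$-dimension $\omega(A,q)$ even as an element of the larger functor $\HH^1(-,A)$.
\end{Theorem}

The proof uses a second result of Karpenko and Merkurjev, in the form recalled in \cite[Section 2]{LMMR}.

\begin{Proposition}[{\cite[Theorem 4.4 and Remark 4.5]{KM}}]\label{prop:index}
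Suppose $k$ contains the $p$-th roots of unity. Let $G$ be a finite group scheme over $k$ with a central subgroup $Z\simeq\mu_p^r$. There are an extension $F/k$ and a class $\tau\in\HH^1(F,G/Z)$ with the following property. For every character $\chi$ of $Z$, the index of $\chi_*(\partial\tau)\in\Br(F)$ is the greatest common divisor of the dimensions of the $k$-representations of $G$ on which $Z$ acts by $\chi$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:fixedA}]
For the upper bound, let $K$ be $p$-closed and let $k_1$ be the algebraic closure of $k$ in $K$. Then $\Gal_{k_1}$ is a pro-$p$ group, so it stabilizes a generating set of characters of $A[q]$ of size $\omega(A,q)$. This gives a faithful representation of $A[q]$ over $k_1$ of that dimension. The group $\HH^1(K,A)$ is $p$-primary, so every element of $\HH^1(K,A)[n]$ lifts to $\HH^1(K,A[q])$. The lift descends to a field of transcendence degree at most $\omega(A,q)$.

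For the lower bound we may replace $k$ by a $p$-closure, so that $\Gal_k$ acts on $M=A^\vee[q](\overline k)$ through $S$. Let $Z\subset A[q]$ be the subgroup whose character group is
\[
	\overline M=M\Big/\Big(pM+\sum_{\sigma\in S}(\sigma-1)M\Big)\simeq\F_p^r\,.
\]
For $\chi\in\overline M$, let $m(\chi)$ be the least size of an $S$-orbit in $M$ lying over $\chi$. The irreducible $k$-representations of $A[q]$ correspond to the $S$-orbits in $M$, and the sizes of these orbits are powers of $p$. So Proposition~\ref{prop:index} gives $\tau\in\HH^1(F,A[q]/Z)$ with $\ind\chi_*(\partial\tau)=m(\chi)$ for all $\chi$. These indices are unchanged over a $p$-closure, so we may assume that $F$ is $p$-closed.

Choose a basis $\chi_1,\dots,\chi_r$ of $\overline M$ inductively, taking $\chi_i$ outside the span of its predecessors with $m(\chi_i)$ as small as possible. The basis begins with a basis of the kernel of $\chi\mapsto\chi_*(\partial\tau)$, and the sequence $\beta_i=\chi_{i*}(\partial\tau)$ is minimal. Choose an orbit of size $m(\chi_i)$ over each $\chi_i$. The union of these orbits generates $M$, by Nakayama's lemma for the local ring $(\Z/q\Z)[S]$. Thus
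\[
	\sum_i\ind(\beta_i)=\sum_im(\chi_i)\ge\omega(A,q)\,.
\]

Now apply Section~\ref{sec:coverings} to the image $\xi'\in\HH^1(F,A/Z)$ of $\tau$. Over $L$ the class $\tau$ lifts to $\HH^1(L,A[q])$, and we take $\xi_L$ to be the image of such a lift. The generic covering $\xi$ is then killed by $q$. Suppose that $K'/K$ has degree prime to $p$ and that $\xi_{K'}$ descends to $K_0\supset k$. Theorem~\ref{thm:lower} gives $\trdeg_kK_0\ge\trdeg_F(FK_0)\ge\omega(A,q)$.
\end{proof}

\subsection{Absolute essential dimension}
When no auxiliary extensions are allowed, the following observation takes the place of Theorem~\ref{thm:incompressible}.

\begin{Lemma}\label{lem:rigid}
Suppose $K_0$ is algebraically closed in $K$, and $B$ is an abelian variety over $K_0$ with $B(K)=B(K_0)$. Then $T(K)=T(K_0)$ for every $B$-torsor $T$ over $K_0$.
\end{Lemma}

\begin{proof}
Since $T$ has finite order, there is a finite $K_0$-morphism $T\to B$. Any $K$-point of $T$ lies in the fiber over a $K_0$-point, and so is algebraic over $K_0$.
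\end{proof}

\begin{Proposition}\label{prop:absolute}
We have $\ed(\WC_n(A))=\ed(A[n])$. If $n=q$ and $\Gal_k$ acts on $A^\vee[q]$ through a $p$-group, then both are equal to $\omega(A,q)$.
\end{Proposition}

\begin{proof}
The surjection $\HH^1(-,A[n])\to\WC_n(A)$ gives one inequality. Let $V$ be a faithful representation of $A[n]$, and let $\eta$ be the generic torsor over $K=k(V/A[n])$. Then $\ed(\eta)=\ed(A[n])$ \cite[Section 6]{BF}, and $A(K)=A(k)$ because $K$ is unirational. Let $T$ be the $A$-torsor induced by $\eta$, so that $\eta$ is the fiber of $T\to T/A[n]$ over a $K$-point $t$. Suppose $T$ descends to $K_0$, which we may take to be algebraically closed in $K$. By Lemma~\ref{lem:rigid} the point $t$ is defined over $K_0$, and hence so is $\eta$. This proves the first statement.

Under the hypothesis of the second, $A[q]$ has a faithful $k$-representation of dimension $\omega(A,q)$. The result follows from Theorem~\ref{thm:fixedA}.
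\end{proof}

\subsection{Examples}

\begin{Lemma}\label{lem:Sp}
Suppose that $q>1$, that $A$ is principally polarized of dimension $g\ge1$, and that the image of $\Gal_k$ on $A[q]$ contains $\Sp_{2g}(\Z/q\Z)$. Then $\omega(A,q)=q^{2g}/p$.
\end{Lemma}

\begin{proof}
The $p$-group $S$ fixes a nonzero linear form $\ell:A[q]\to\F_p$. For $c\ne0$, the set $\ell^{-1}(c)$ has $q^{2g}/p$ elements and generates $A[q]$. Every generating set meets one of these sets, so it suffices to show that $S$ is transitive on each of them.

The intersection $S\cap\Sp_{2g}(\Z/q\Z)$ is the preimage of a Sylow $p$-subgroup of $\Sp_{2g}(\F_p)$. That Sylow subgroup contains the unipotent radical of the stabilizer of the line spanned by $\ell$, which acts transitively on $\{v\in\F_p^{2g}:\ell(v)=c\}$. Finally, the kernel of $\Sp_{2g}(\Z/q\Z)\to\Sp_{2g}(\F_p)$ acts transitively on the lifts of any nonzero vector.
\end{proof}

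Suppose for instance that $E$ is an elliptic curve over a number field and $p\mid n$.
\begin{enumerate}
	\item If $E$ has no complex multiplication over $\overline k$, then $\ed_p(\WC_n(E))=q^2/p$ for all $p$ outside a finite set depending only on $E$. This follows from Lemma~\ref{lem:Sp} and Serre's open image theorem \cite{Serre}.
	\item Suppose $E$ has complex multiplication by a maximal order $\calO$ unramified at $p$, and the image of Galois on $E[q]$ is $(\calO/q\calO)^\times$. Then $S=1+p\calO$ acts trivially modulo $p$, so two orbits of primitive vectors are needed. We find $\ed_p(\WC_n(E))=2q/p$ if $p$ splits in $\calO$, and $2q^2/p^2$ if $p$ is inert.
\end{enumerate}

\section{Varying the abelian variety}

For $g\ge1$, let $\calT_{g,n}(K)$ be the set of isomorphism classes of pairs $(A,T)$, where $A$ is a principally polarized abelian variety of dimension $g$ over $K$ and $T$ is an $A$-torsor of period dividing $n$.

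\begin{Theorem}\label{thm:moduli}
If $q>2$, then $\ed_p(\calT_{g,n})=g(g+1)/2+q^{2g}/p$.
\end{Theorem}

The upper bounds here and in the next section rest on a standard fact.

\begin{Lemma}\label{lem:stack}
Let $\calY$ be a separated Deligne--Mumford stack of finite type over $k$. An object of $\calY(K)$ with trivial geometric automorphism group has essential dimension at most $\dim\calY$.
\end{Lemma}

\begin{proof}
The locus with trivial inertia is an open substack of $\calY$ and an algebraic space. Its essential dimension equals its dimension \cite[Example 2.4]{BRV}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
For the upper bound, let $\calY$ be the stack of quadruples $(A,\Omega,Q,f)$ of the following kind. Here $A$ is a principally polarized abelian scheme of relative dimension $g$, $\Omega\subset A^\vee[q]$ is an open and closed subscheme of degree $q^{2g}/p$, and $Q$ is an $A[q]$-torsor. \'Etale locally, the algebra of functions on $Q$ is a direct sum of eigenlines, one for each character of $A[q]$. Those indexed by $\Omega$ span a vector bundle $V(Q,\Omega)$ of rank $q^{2g}/p$, and $f$ is a section of this bundle. The stack $\calY$ is separated, Deligne--Mumford and of finite type, and has dimension $g(g+1)/2+q^{2g}/p$.

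Let $(A,T)\in\calT_{g,n}(K)$ with $K$ $p$-closed. Then $T$ is induced from an $A[q]$-torsor $Q$. The pro-$p$ group $\Gal_K$ fixes a nonzero linear form $\ell:A^\vee[q]\to\F_p$, and we take $\Omega=\ell^{-1}(1)$, which generates $A^\vee[q]$.

We claim that the finite group of geometric automorphisms of $(A,\Omega,Q)$ acts faithfully on $V(Q,\Omega)$. An automorphism acting trivially preserves each eigenline, so it fixes $\Omega$ pointwise and acts trivially on $A^\vee[q]$. Since $q\ge3$, it is the identity on $A$ \cite[\S21, Theorem 5]{Mumford}. It therefore acts on $Q$ as translation by a point of $A[q]$. Every character in $\Omega$ is trivial on this point, so the point is $0$. This proves the claim. As $K$ is infinite, some $K$-rational vector $f$ has trivial stabilizer. Lemma~\ref{lem:stack} applied to $(A,\Omega,Q,f)$ gives the upper bound.

For the lower bound, choose $N\ge3$ prime to $p$. Let $k_1$ be the function field over $k(\mu_N)$ of the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure, and let $A/k_1$ be the generic member. The moduli space of level $qN$ is geometrically irreducible, so the image of $\Gal_{k_1}$ on $A[q]$ contains $\Sp_{2g}(\Z/q\Z)$. Let $T$ be the torsor, over some $K\supset k_1$, provided by the second statement of Theorem~\ref{thm:fixedA} with base field $k_1$.

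Suppose $K'/K$ has degree prime to $p$, and $(A,T)_{K'}$ descends to a pair $(A_0,T_0)$ over a field $K_0\supset k$. We may assume that $K_0$ is algebraically closed in $K'$. It contains the field of moduli of $A$, and hence contains $k_1$. The scheme of isomorphisms between two polarized abelian varieties is finite, so the given isomorphism $(A_0)_{K'}\simeq A_{K'}$ is defined over $K_0$. Thus $T_{K'}$ descends to $K_0$ as an $A$-torsor. By Lemma~\ref{lem:Sp}, $\trdeg_{k_1}K_0\ge q^{2g}/p$. Since $\trdeg_kk_1=g(g+1)/2$, the theorem follows.
\end{proof}

\section{Genus $1$ curves of given period and index}

A genus $1$ curve $C$ over $K$ is canonically a torsor under its Jacobian, so $\calT_{1,n}$ is the functor of genus $1$ curves of period dividing $n$. Recall the exact sequence
\[
	0\to\Pic(C)\to\Pic_C(K)\xrightarrow{\ \Theta\ }\Br(K)\,,
\]
where $\Pic_C$ is the Picard scheme. The period and the index of $C$ are the least positive degrees occurring in $\Pic_C(K)$ and in $\Pic(C)$, respectively. If $\lambda\in\Pic_C(K)$ has positive degree, then $\Theta(\lambda)$ is the class of a Severi--Brauer variety of dimension $\deg(\lambda)-1$, so its index divides $\deg(\lambda)$.

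Let $\calC_{P,I}$ be the functor of isomorphism classes of genus $1$ curves of period dividing $P$ and index dividing $I$.

\begin{Theorem}\label{thm:PI}
If $P$ and $I$ are powers of $p$ with $P<I<P^2$, then $\ed(\calC_{P,I})=I+1$.
\end{Theorem}

We prove this at the end of the section.

\subsection{Upper bounds}

\begin{Lemma}\label{lem:upper}
A genus $1$ curve $C$ over $K$, together with a line bundle $\mathcal L$ of degree $e\ge3$, descends to a field of transcendence degree at most $e$ over $k$.
\end{Lemma}

\begin{proof}
The geometric automorphisms of $C$ that preserve the class of $\mathcal L$ form a finite group. It acts faithfully on $|\mathcal L|$, because $\mathcal L$ is very ample. Since $K$ is infinite, there is a reduced $K$-rational divisor $D\in|\mathcal L|$ such that $(C,D)$ has no nontrivial geometric automorphism. Apply Lemma~\ref{lem:stack} to the $e$-dimensional stack $[\mathcal M_{1,e}/S_e]$.
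\end{proof}

\begin{Corollary}\label{cor:genus1}
If $q>2$, then $q^2/p+1=\ed_p(\calT_{1,n})\le\ed(\calT_{1,n})\le n^2$.
\end{Corollary}

\begin{proof}
The equality is Theorem~\ref{thm:moduli}. If $\lambda\in\Pic_C(K)$ has degree $n$, then $n\lambda$ is the class of a line bundle of degree $n^2$. Descend $C$ and this line bundle by Lemma~\ref{lem:upper}. The class $\lambda$ is defined over a finite extension of the resulting field inside $K$.
\end{proof}

\subsection{A curve with many parameters}
Let $P$ and $I$ be as in Theorem~\ref{thm:PI} and put $m=I/P$. Then $p$ divides both $m$ and $P/m$. Let $F_0$ be an algebraic closure of the rational function field $k(j)$, and let $E/F_0$ be an elliptic curve with invariant $j$. Put $F_1=F_0(E)$, and let $x\in E(F_1)$ be the generic point. Since $E$ has no complex multiplication,
\[
	E(F_1)=E(F_0)\oplus\Z x\,.
\]

Over an extension of $F_0$, the group $\HH^1(-,E[P])$ classifies $E$-torsors $C$ equipped with a rational divisor class $\lambda$ of degree $P$ \cite[Section 1]{CFOSS}. Replacing $\lambda$ by $\lambda+y$, for a rational point $y$ of $E$, adds the Kummer class $\delta(y)$, for a suitable choice of sign in the definition of $\delta$. We may choose an isomorphism $E[P]\simeq\mu_P\times\mu_P$ so that the pair with class $(a,b)$ has $\Theta(\lambda)$ equal to the symbol $(a,b)_P$. Indeed, over the algebraically closed field $F_0$, the action of $E[P]$ on $|P\cdot0_E|$ is the standard projective representation of $(\Z/P\Z)^2$, whose twists give the symbol algebras. This description of the obstruction is due to O'Neil \cite{ONeil}.

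Write $\delta(x)=(f_1,f_2)$ with $f_i\in F_1^\times$. The extension $F_1(f_1^{1/P},f_2^{1/P})/F_1$ corresponds to multiplication by $P$ on $E$, so it has degree $P^2$. Let $F=F_1(s,t)$ be a rational function field, and let $(C,\lambda)$ be the pair over $F$ with class $(s,t)$. For $y\in E(F_0)+bx$ we have $\Theta(\lambda+y)=(sf_1^b,tf_2^b)_P$. By Tsen's theorem $(f_1,f_2)_P=0$. Since $\Theta$ is a homomorphism, it follows that
\begin{equation}\label{eq:alpha}
	\Theta(m\lambda+y)=\alpha_b:=(s,t^mf_2^b)_P+(f_1^b,t)_P\qquad\text{for }y\in E(F_0)+bx\,.
\end{equation}

\begin{Lemma}\label{lem:alpha}
The class $\alpha_1\in\Br(F)$ has index $I$. If $\alpha_b=c\alpha_1$ for integers $b$ and $c$, then $b\equiv c\equiv1\pmod p$.
\end{Lemma}

\begin{proof}
The index divides $\deg(m\lambda+x)=I$. For the reverse inequality we pass to $F_1((t))((s))$. Let $R$ be the extension of $F_1((t))$ generated by an element $w$ with $w^P=t^mf_2$. Then $\rho=w^{P/m}/t$ is an $m$-th root of $f_2$, and $R=F_1(\rho)((w))$ has degree $P$ over $F_1((t))$. By the index formula for complete discretely valued fields \cite[Theorem 5.15]{JW}, the index of $\alpha_1$ over $F_1((t))((s))$ is $P$ times the index of $(f_1,t)_P$ over $R$. The residue of the latter symbol is, up to inversion, the class of $f_1^{P/m}$ in $F_1(\rho)^\times/F_1(\rho)^{\times P}$. This class has order $m$, because $[F_1(f_1^{1/P},f_2^{1/P}):F_1]=P^2$. Hence $\ind(\alpha_1)\ge Pm=I$.

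If $\alpha_b=c\alpha_1$, then taking residues at $s$ shows that $t^{m(1-c)}f_2^{b-c}$ is a $P$-th power in $F_1(t)$. So $c\equiv1\pmod{P/m}$ and $b\equiv c\pmod P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PI}]
Any curve in $\calC_{P,I}(K)$ carries a line bundle of degree $I\ge3$. By Lemma~\ref{lem:upper}, the two descend to a field of transcendence degree at most $I$. A divisor class of degree $P$ is a $K$-point of the curve $\Pic^P$, so defining it costs at most one more parameter. Hence $\ed(\calC_{P,I})\le I+1$.

For the lower bound, let $C/F$ be the curve constructed above. Let $X$ be the Severi--Brauer variety of dimension $I-1$ with class $\alpha_1$, and put $K=F(X)$. Then $m\lambda+x$ is the class of a line bundle on $C_K$, so $C_K\in\calC_{P,I}(K)$. A geometrically rational variety has no nonconstant map to $E$, so $E(K)=E(F)=E(F_1)$.

Suppose $C_K$ descends to $C_0\in\calC_{P,I}(K_0)$. We may assume that $K_0$ is algebraically closed in $K$. It contains $j$, and hence contains $F_0$. As in the proof of Theorem~\ref{thm:moduli}, the identification of the Jacobian of $C_0$ with $E$ is defined over $K_0$. Choose $\lambda_0\in\Pic_{C_0}(K_0)$ of degree $P$ and $\mathcal L_0\in\Pic(C_0)$ of degree $I$. Over $K$ we can write
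\[
	\lambda_0=\lambda+y\,,\qquad\mathcal L_0=m\lambda+z\,,\qquad\text{with }y\in E(F_0)+ax\,,\quad z\in E(F_0)+bx\,.
\]
By \eqref{eq:alpha}, the class $\alpha_b$ is split by $K$. Amitsur's theorem \cite[Theorem 5.4.1]{GS} gives $\alpha_b=c\alpha_1$ for some $c$, and Lemma~\ref{lem:alpha} shows that $b$ and $c$ are prime to $p$.

The point $z-my=\mathcal L_0-m\lambda_0$ lies in $E(K_0)$. Its coefficient of $x$ is $b-ma$, which is nonzero because $p\mid m$. So $x$ is algebraic over $K_0$, and therefore $F_1\subset K_0$.

Let $K_1$ be the algebraic closure of $FK_0$ in $K$. The isomorphism of torsors $(C_0)_K\simeq C_K$ is a $K$-point of an $E$-torsor over $K_1$, so by Lemma~\ref{lem:rigid} it is defined over $K_1$. Thus $m\lambda+z$ is the class of a line bundle on $C_{K_1}$. So $K_1$ splits $\alpha_b$, and hence splits $\alpha_1$. A point of $X(K_1)$ gives a rational map $X\dashrightarrow X$ whose image has dimension at most $\trdeg_FK_1$. Karpenko's theorem says that every rational self-map of the Severi--Brauer variety of a division algebra of prime power degree is dominant (\cite[Theorem 2.1]{Karpenko}; see also \cite[Section 4]{BRV}). Therefore $\trdeg_FK_1\ge I-1$. Since $F_1$ is contained in both $F$ and $K_0$, we conclude that
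\[
	\trdeg_kK_0=2+\trdeg_{F_1}K_0\ge2+\trdeg_FK_1\ge I+1\,.\qedhere
\]
\end{proof}

\begin{Remark}
By Lemma~\ref{lem:upper}, the curve $C_K$ does descend to a curve of index dividing $I$ over a field of transcendence degree at most $I$. The proof shows that the period of every such descent exceeds $P$.
\end{Remark}

\end{document}
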